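\documentclass[english,11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,enumerate,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{rk}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\def\O{\mathcal{O}}

\begin{document}

\title[Theta values and the Montgomery--Rohrlich theorem]{Special theta values and the Montgomery--Rohrlich theorem for CM fields}
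\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a CM field with maximal real subfield $F$ and odd relative discriminant, and let $\lambda$ be a canonical Hecke character of $K$ with root number $+1$. Montgomery and Rohrlich proved that $L(1,\lambda)\neq0$ when $F=\Q$. We prove the same for every non-biquadratic quartic $K$. In arbitrary degree we prove it whenever the primes of $F$ above $2$ split in $K$ and some prime $p\geq5$ divides the discriminant of $K$ exactly once. If all conditions at $2$ are dropped, and bounded extra ramification is allowed, we show that there are only finitely many exceptions in each degree. The proofs use the Galois action to reduce each statement to the non-vanishing of a single special theta value.
\end{abstract}

\maketitle

\section{Introduction}

{\let\thefootnote\relax\footnotetext{2020 Mathematics Subject Classification: 11G15, 11F67, 14K22, 14K25.\\Key words: theta functions, complex multiplication, Hecke L-series, non-vanishing.}}

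Let $K$ be a CM field of degree $2g$ and discriminant $D_K$, and let $F$ be its maximal real subfield. We write $\kappa$ for the quadratic character of $K/F$ and $\fD$ for the relative different. For a CM type $\Phi$ we put $N_\Phi(\alpha)=\prod_{\phi\in\Phi}\phi(\alpha)$. A Hecke character $\lambda$ of $K$ with conductor $\ff$ will be called \emph{self-dual} (of type $\Phi$) if
\begin{equation}
\lambda(\alpha\O_K)=N_\Phi(\alpha),\qquad \lambda(\mathfrak b\O_K)=\kappa(\mathfrak b)\,N_{F/\Q}(\mathfrak b)
\end{equation}
for all $\alpha\equiv1\pmod{\ff}$ and all ideals $\mathfrak b$ of $F$ prime to $\ff\fD$. It is \emph{canonical} if moreover $K/F$ is unramified above $2$ and $\ff=\fD$, the smallest possible conductor (see \cite{Ro3}). The series $L(s,\lambda)$ has a functional equation under $s\mapsto2-s$ with root number $W(\lambda)=\pm1$, so $L(1,\lambda)=0$ if $W(\lambda)=-1$. Can the central value of a canonical character vanish when $W(\lambda)=1$?

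For $g=1$ it cannot. This was proved by Rohrlich \cite{Ro1} for prime discriminants and by Montgomery and Rohrlich \cite{MR} in general. Rodriguez Villegas and Zagier \cite{RV,RVZ} then showed that these central values are squares of sums of special theta values.

Rodriguez Villegas and T.~Yang \cite{RVY} extended the formula to CM fields and obtained a criterion for non-vanishing. In the non-biquadratic quartic case, Yang \cite{Y2} related the question to the non-vanishing of theta functions at CM points of Hilbert modular surfaces. Masri and Yang \cite{MY} deduced a non-vanishing theorem for CM fields from an asymptotic formula for the average of the central values, and L.~Yang \cite{LY} has recently obtained quantitative non-vanishing results using subconvexity. These analytic results are asymptotic in the relative discriminant. Burungale, Hida and Tian \cite{BH,BT} used the Zariski density of CM points, in a Rankin--Selberg setting with $F$ fixed, to show that the number of non-vanishing twists grows with the discriminant.

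Our starting point is Bengoechea's work \cite{Be} on the special theta values $\theta_\chi(i)$ of Dirichlet characters, which had been studied numerically by Cohen and Zagier \cite{CZ}. She showed that suitably normalised values form Galois orbits, so that one non-zero value forces a whole family to be non-zero. We do not pursue the values $\theta_\chi(i)$ themselves. We apply the same plan to Siegel theta series at CM points, where it gives the non-vanishing of individual $L$-values. Except in the quartic case we need the following condition, which fails only when the part of $D_K$ prime to $6$ is a powerful number:
\begin{equation}\tag{P}\label{P}
\text{some prime $p\geq5$ divides $D_K$ exactly once.}
\end{equation}

We prove three results.
\begin{enumerate}[(i)]
\item If \eqref{P} holds and the primes of $F$ above $2$ split in $K$, then $L(1,\lambda)\neq0$ for every canonical $\lambda$ (Theorem \ref{main1}). The degree, the field $F$, the CM type and the class numbers are arbitrary.
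\item If $K$ is quartic and not biquadratic, then $L(1,\lambda)\neq0$ for every canonical $\lambda$ with $W(\lambda)=1$ (Theorem \ref{main2}).
\item For given $g$ and $n$, only finitely many pairs $(K,\lambda)$ satisfying \eqref{P}, $\ff\mid n\fD$ and $W(\lambda)=1$ have $L(1,\lambda)=0$ (Theorem \ref{main3}). Here $F$ is allowed to vary.
\end{enumerate}
The non-zero theta value comes from ordinary reduction at $2$ in (i), from curves of genus two in (ii), and from the Andr\'e--Oort theorem in (iii). We give no effective bound for the exceptions in (iii). Statements (i) and (ii) fail for biquadratic fields (Remark \ref{sharp}). By a theorem of Nekov\'a\v r \cite[Theorem B$'$]{Ne}, used as in \cite[Corollary 1.2]{BHTY}, the non-vanishing of $L(1,\lambda)$ implies that the CM abelian variety over $K$ attached to $\lambda$ has Mordell--Weil rank zero.

\section{Modularity}

In this section we attach a special theta value to a self-dual character. We write $\underline e(x)=e^{2\pi ix}$, $\A=\R\times\A_{\mathrm f}$ for the ad\`eles of $\Q$, and $\psi$ for the character of $\A/\Q$ which equals $\underline e$ on $\R$. We regard $\bar\Q$ as a subfield of $\CC$.

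Let $V=\Q^g\times\Q^g$, with the symplectic form $E((a,b),(a',b'))=a\cdot b'-a'\cdot b$. For $\mathbf f$ in the Schwartz space $\cS(\A^g)$ and $(a,b)\in V\otimes\A$ we put
$$
\rho(a,b)\mathbf f(x)=\psi\Big(b\cdot x+\frac{a\cdot b}2\Big)\,\mathbf f(x+a),\qquad \Theta(\mathbf f)=\sum_{x\in\Q^g}\mathbf f(x).
$$
Then $\rho(w)\rho(w')=\psi(E(w,w')/2)\rho(w+w')$. Up to isomorphism, the pair $(\rho,\Theta)$ does not depend on the symplectic basis of $V$ (see \cite{We}).

For $\tau$ in the Siegel half-space $\mathcal H_g$ let $f_\tau(x)=\underline e(x\cdot\tau x/2)$ be the corresponding Gaussian on $\R^g$. For $f\in\cS(\A_{\mathrm f}^g)$ we define
\begin{equation}
\theta_f(\tau)=\Theta(f_\tau\otimes f)=\sum_{x\in\Q^g}f(x)\,\underline e(x\cdot\tau x/2).
\end{equation}
The square of $\theta_f$ is a modular form of weight $1$ for a congruence subgroup. When $f$ is the characteristic function of $\hat\Z^g$ we get Riemann's theta constant $\vartheta(\tau)$.

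The map $(a,b)\mapsto\tau a+b$ identifies $V_\R$ with $\CC^g$, and $V_\R/\Z^{2g}$ with the principally polarised abelian variety $A_\tau=\CC^g/(\tau\Z^g+\Z^g)$. An element of $\Sp(V_\R)$ preserves the line spanned by $f_\tau$ if and only if it is $\CC$-linear.

Let $Q$ be a quadratic form on $(\Z/2\Z)^{2g}$ with polar form $E$. The solutions of
\begin{equation}\label{char}
\rho(w)f=(-1)^{Q(w)}f\qquad(w\in\hat\Z^{2g})
\end{equation}
form a line, and $\theta_f$ is a classical theta constant with half-integral characteristic. The function $f$ is even if and only if $Q$ has Arf invariant $0$. In that case we can choose the symplectic basis of $\Z^{2g}$ so that $Q(a,b)=a\cdot b$, because $\Sp_{2g}(\Z)\to\Sp_{2g}(\Z/2\Z)$ is surjective. For this form $\theta_f$ is a multiple of $\vartheta$.

Now let $\lambda$ be a self-dual character of $K$. Given $\xi\in K^\times$ with $\bar\xi=-\xi$, we take
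$$
V=K,\qquad E(x,y)=\Tr_{K/\Q}(\xi x\bar y).
$$
The torus $T=\{t:t\bar t=1\}$ is a maximal torus of $\Sp(V)$. For a place $v$ of $F$, let $K_v=K\otimes_FF_v$, let $T_v\subset K_v^\times$ be the group of elements of norm $1$, and let $T_v^0$ be its maximal compact subgroup. We denote by $\lambda_v$ the components of the unitary id\`ele class character attached to $\lambda$; they restrict to $\kappa_v$ on $F_v^\times$.

These data define a unitary Weil representation $\omega=\otimes\,\omega_v$ of $T(\A)$ on the space of $\rho$ (see \cite{Ku}). It satisfies
\begin{equation}\label{weil}
\omega(t)\rho(w)\omega(t)^{-1}=\rho(tw),\qquad \Theta\circ\omega(t)=\Theta\quad\text{for }t\in T(\Q).
\end{equation}
The representation $\omega_v$ depends on $\xi$ only through its class modulo norms from $K_v^\times$. There is one class if $v$ splits in $K$ and there are two otherwise. We call a class \emph{admissible} if $\omega_v$ has a non-zero vector fixed by $T_v^0$.

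We also need the following quotient of the class group of $K$:
$$
C=\{\text{fractional ideals }\fa\}\,/\,\{\fa:\ \fa\bar\fa^{-1}=u\O_K\text{ with }u\bar u=1\}.
$$
The map $\fa\mapsto\fa\bar\fa^{-1}$ identifies $C$ with $T(\Q)\backslash T(\A)/\prod_vT_v^0$.

The next proposition collects known facts on the theta correspondence for $(\mathrm U(1),\mathrm U(1))$. See \cite{Ku,Rog,HKS,Y1}, and \cite{Bo} for a recent account.

\begin{prop}[Kudla, Rogawski, Harris--Kudla--Sweet, Yang]\label{known}\
\begin{enumerate}[(i)]
\item If $v$ is real, so that $\lambda_v(z)=(z/|z|)^{\pm1}$, then exactly one class is admissible, and the fixed vector is a Gaussian.
\item If $v$ splits, the two factors of $K_v=F_v\times F_v$ act on $\cS(F_v)$ by translations and by multiplications by additive characters, and
$\omega_v(t,t^{-1})f(x)=\lambda_v(t,1)|t|^{1/2}f(tx)$.
\item If $v$ is finite and not split, each character of $T_v$ occurs in $\omega_v$ for exactly one of the two classes. For $t\neq1$ we have
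\begin{equation}\label{coef}
\langle\omega_v(t)f,f\rangle=\gamma_v\,\frac{\lambda_v(1-t)}{|1-t|_{K_v}^{1/2}}\int_{K_v}\psi\big(\Tr(c_t\,w\bar w)\big)\,\langle\rho(w)f,f\rangle\,dw.
\end{equation}
Here $c_t\in F_v$, the measure is self-dual for $\psi\circ E$, and $\gamma_v$ has absolute value $1$ and does not depend on $t$.
\item If $W(\lambda)=1$, some $\xi\in K^\times$ is admissible at all places.
\item Let $\eta$ be a character of $C$. If $\int_{T(\Q)\backslash T(\A)}\Theta(\omega(t)\mathbf f)\,\eta(t)\,dt\neq0$ for some $\mathbf f$, then $L(1,\lambda\eta)\neq0$.
\end{enumerate}
\end{prop}

Formula \eqref{coef} comes from doubling. Its left side is obtained by applying $(t,1)\in\mathrm U(1,1)$ to the function $w\mapsto\langle\rho(w)f,f\rangle$ and evaluating at $0$. Its right side is given by the Bruhat decomposition of $(t,1)$, whose lower left entry is proportional to $1-t$. Other normalisations replace $\lambda_v$ or $\eta$ by their inverses, which affects nothing below.

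We call a finite place $v$ \emph{good} if $K_v/F_v$ and $\lambda_v$ are both unramified, or if $v$ is odd and ramified and $\lambda_v$ has conductor exponent $1$. For a canonical character all finite places are good.

Let $v$ be good and let $\cL_v$ be a fractional ideal of $K_v$ which is self-dual for $E$. Choose an integer $\delta\in K_v$ with $\delta+\bar\delta=1$, taking $\delta=(1,0)$ if $v$ splits, and put
$$
\varepsilon_v(w)=\psi\big(E(\delta w,w)/2\big)=\pm1\qquad(w\in\cL_v).
$$
This sign is $1$ when $v$ is odd. Since $E(\delta w,w')+E(\delta w',w)=E((2\delta-1)w,w')$, the map $w\mapsto\varepsilon_v(w)\rho(w)$ is a representation of $\cL_v$. By the Stone--von Neumann theorem its invariants form a line. We call a unit vector $f_v$ on this line a \emph{lattice vector}. The group $T_v^0$ preserves $\cL_v$ and $\varepsilon_v$, so it acts on $f_v$ by a character $\nu_v$.

\begin{lemma}\label{local}
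Let $v$ be good. For the admissible class there is a lattice vector, and $\nu_v=1$. If $v$ is ramified, there is also a lattice vector for the other class, and it has $\nu_v(-1)=-1$.
\end{lemma}

\noindent\textbf{Proof.} An ideal $\cL_v$ is self-dual when $\xi\cL_v\bar\cL_v$ is the inverse of the absolute different of $K_v$.

If $v$ splits, such an ideal exists and $\varepsilon_v$ is trivial on its two factors. So $f_v$ is a multiple of the characteristic function of an ideal of $F_v$, and Proposition \ref{known}(ii) gives $\nu_v=1$.

Suppose that $v$ does not split and that $\cL_v$ exists. The coefficient $\langle\rho(w)f_v,f_v\rangle$ equals $\varepsilon_v(w)$ on $\cL_v$ and vanishes elsewhere. Let $t\in T_v$ be such that $1-t$ is a unit. The integral in \eqref{coef} then has absolute value $1$. It is the mean over $\cL_v$ of a continuous function of absolute value $1$ which equals $1$ at the origin, so it equals $1$. Hence
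\begin{equation}\label{nu}
\nu_v(t)=\gamma_v\,\lambda_v(1-t)\qquad\text{if $1-t$ is a unit.}
\end{equation}

If $v$ is inert, the two classes are distinguished by the parity of the valuation of $\xi$, so $\cL_v$ exists for one of them. By \eqref{nu}, $\nu_v$ is constant outside a subgroup of index $q+1\geq3$, where $q$ is the order of the residue field of $F_v$. Therefore $\nu_v=1$, and this class is the admissible one.

If $v$ is ramified, $\xi$ and the absolute different both have odd valuation in $K_v$, so $\cL_v$ exists for both classes. Reduction modulo the maximal ideal maps $T_v$ onto $\{\pm1\}$. By \eqref{nu}, $\nu_v$ takes the constant value $\gamma_v\lambda_v(2)$ on the fibre above $-1$, so it factors through $\{\pm1\}$. By Proposition \ref{known}(iii) the two classes give different characters. Thus one of them is trivial and the other is not. \hfill$\square$

\medskip
Suppose that $\xi$ is admissible at the real places, and choose a symplectic basis of $V$. The vector fixed by $T(\R)$ is a Gaussian $f_\tau$. As $T(\R)$ spans $K\otimes\R$, the field $K$ acts $\CC$-linearly, so $A_\tau$ has complex multiplication by $K$. We call $\tau$ the \emph{CM point} of these data.

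\begin{prop}\label{criterion}
Let $\xi$ be admissible at all places, with CM point $\tau$, and let $f\in\cS(\A_{\mathrm f}^g)$ be fixed by $T_v^0$ for all finite $v$. Then $f$ is even. If $\theta_f(\tau)\neq0$, then $L(1,\lambda\eta)\neq0$ for some character $\eta$ of $C$.
\end{prop}

\noindent\textbf{Proof.} By \eqref{weil} and Schur's lemma, $\omega(-1)$ is a multiple of the operator $\mathbf f(x)\mapsto\mathbf f(-x)$. Both preserve $\Theta$, so they are equal, and $f$ is even.

The function $t\mapsto\Theta(\omega(t)(f_\tau\otimes f))$ factors through $C$ and takes the value $\theta_f(\tau)$ at $t=1$. If this value is not zero, some Fourier coefficient of the function is not zero, and Proposition \ref{known}(v) applies. \hfill$\square$

\section{Galois action}

We now remove the unknown twist $\eta$ from Proposition \ref{criterion}. Conjugacy results of this kind go back to Rohrlich \cite{Ro2}; see also \cite{Y2} for quartic fields. We prove the form we need in full. Let $M\subset\bar\Q$ be the Galois closure of $K$ and $K^*$ the reflex field of $\Phi=\{\phi_1,\dots,\phi_g\}$, that is, the fixed field of the stabiliser of $\Phi$.

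\begin{theorem}\label{orbit}
Let $\lambda$ be self-dual. Suppose that $K$ satisfies \eqref{P}, or that $K$ is quartic and not biquadratic and $\lambda$ is canonical. Then for each character $\eta$ of $C$ there is $\sigma\in\Gal(\bar\Q/\Q)$ with $\lambda\eta=\sigma\circ\lambda$.
\end{theorem}

We need three lemmas. In the last two we use the following observation. If $\fa^h=\alpha\O_K$ and $\alpha/\bar\alpha=u^h$ with $u\in K$, then $\fa$ is trivial in $C$. Indeed, $u$ generates $\fa\bar\fa^{-1}$, and $u\bar u$ is a totally positive root of unity.

\begin{lemma}\label{inertia}
Assume \eqref{P}. The inertia groups above $p$ in $\Gal(M/\Q)$ have order $2$, and their generators act on the embeddings of $K$ as the $g$ transpositions $(\phi_j\ \bar\phi_j)$. All CM types of $K$ are conjugate and primitive. The only roots of unity in $K^*$ are $\pm1$.
\end{lemma}

\noindent\textbf{Proof.} We have $|D_K|=D_F^2\,N_{K/\Q}(\fD)$. So $p$ is unramified in $F$, and exactly one prime of $F$ above $p$ ramifies in $K$, this prime having degree one. An inertia group is therefore generated by a transposition $(\phi\ \bar\phi)$. By transitivity all $g$ of them occur, and hence all CM types are conjugate.

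If a type were induced from a proper CM subfield, all its conjugates would be induced from that subfield, and no two of them could differ in just one embedding. So all types are primitive.

Finally, $\Gal(M/\Q)$ is generated by the stabiliser of $\Phi$ and the transpositions, which are conjugate to each other. Thus $K^*\cap\Qab$ is $\Q$ or a quadratic field ramified at $p\geq5$. \hfill$\square$

\begin{lemma}\label{radical}
Assume \eqref{P}. If $\fa$ is prime to $p\ff$ and $\lambda(\fa)\in K^*\Qab$, then $\fa$ is trivial in $C$.
\end{lemma}

\noindent\textbf{Proof.} Put $\beta=\lambda(\fa)$, and choose $h\geq1$ and $\alpha\in K$ with
\begin{equation}\label{beta}
\fa^h=\alpha\O_K,\qquad\beta^h=N_\Phi(\alpha).
\end{equation}
We may multiply $\beta$ by a root of unity, at the cost of replacing $h$ by a multiple and $\alpha$ by a power.

We first arrange that $\beta^2\in K^*$. Take a multiple $m$ of $2h$ with $\beta\in K^*(\mu_m)$. For $\sigma$ in the abelian group $\Gal(K^*(\mu_m)/K^*)$, let $c(\sigma)=\sigma\beta/\beta\in\mu_m$, and let $\sigma$ act on $\mu_m$ by the exponent $a(\sigma)$. From $c(\sigma\sigma')=c(\sigma'\sigma)$ we get
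$$
c(\sigma')^{a(\sigma)-1}=c(\sigma)^{a(\sigma')-1},
$$
which says that $\beta^{a(\sigma)-1}/c(\sigma)\in K^*$. The greatest common divisor of $m$ and the integers $a(\sigma)-1$ is $|\mu_m\cap K^*|=2$. Hence $\beta^2\in\mu_mK^{*\times}$, and we may assume that $\beta^2\in K^*$.

Let $M'=M(\beta)$. As $M\subset M'\subset M\Qab$, we have $M'=MM_0$ with $M_0$ abelian over $\Q$, so $M'/\Q$ is Galois. Since $\beta^2$ is a unit at the primes above $p$, the extension $M'/M$ is unramified there. So the inertia groups above $p$ in $\Gal(M'/\Q)$ still have order $2$.

Their generators are conjugate and so have the same restriction to $M_0$. Each is therefore determined by its restriction to $M$. We call them $\iota_1,\dots,\iota_g$, where $\iota_j$ acts as $(\phi_j\ \bar\phi_j)$. It follows that every element of $\Gal(M'/\Q)$ fixing $\phi_1$ commutes with $\iota_1$. Put
$$
u=\beta/\iota_1\beta,\qquad\text{so that}\qquad u^h=\phi_1(\alpha/\bar\alpha).
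$$

It remains to show that $u\in\phi_1(K)$. The stabiliser of $\phi_1$ is generated by $\iota_2,\dots,\iota_g$ and by the elements $\sigma$ which fix both $\phi_1$ and $\Phi$. Such a $\sigma$ satisfies $\sigma\beta=\pm\beta$ and commutes with $\iota_1$, so it fixes $u$.

For $j\geq2$, the quotient $\iota_ju/u$ is a root of unity, because $\iota_j$ fixes $u^h$. It is congruent to $1$ modulo a prime above $p$, because $\iota_j$ is an inertia element and $u$ is a unit there. Its order is therefore a power of $p$. But $M'$ does not contain $\mu_p$, since the ramification index of $p$ in $M'$ is $2<p-1$. Thus $\iota_ju=u$. \hfill$\square$

\begin{lemma}\label{quartic}
Let $K$ be quartic and not biquadratic, and let $\lambda$ be canonical. If $\fa$ is prime to $2\ff$ and $\zeta\lambda(\fa)\in K^*(i)$ for some root of unity $\zeta$, then $\fa$ is trivial in $C$.
\end{lemma}

\noindent\textbf{Proof.} Here $\Gal(M/\Q)$ is cyclic of order $4$ or dihedral of order $8$, and $K^*$ is again a non-biquadratic quartic CM field (see \cite[\S8.4]{Sh}). The four CM types of $K$ are conjugate, and those containing $\phi_1$ are $\{\phi_1,\phi_2\}$ and $\{\phi_1,\bar\phi_2\}$. So the reflex type norm $N^*:K^{*\times}\to K^\times$ satisfies
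\begin{equation}\label{reflex}
N^*(N_\Phi(\alpha))=N_{K/\Q}(\alpha)\,\alpha/\bar\alpha.
\end{equation}

Put $\beta=\zeta\lambda(\fa)$, and choose $h$ and $\alpha$ as in \eqref{beta} with $8\mid h$. Let $\sigma$ be the non-trivial automorphism of $K^*(i)/K^*$. Then $z=\sigma\beta/\beta$ is a root of unity with $\sigma z=z^{-1}$. Multiplying $\beta$ by $z^r$ changes $z$ into $z^{1-2r}$, so we may assume that the order of $z$ is a power of $2$.

Suppose that this order is at least $8$. Since $(1+z)\beta\in K^*$ and $\beta$ is a unit above $2$, the prime $2$ is totally ramified in $K^*$. An inertia group above $2$ in $\Gal(M/\Q)$ then has order at least $4$, so it contains the central involution, which is complex conjugation. This is impossible, because $K/F$ is unramified above $2$.

Hence $z^4=1$, and $\beta=(1+i)^j\gamma$ with $j\in\Z$ and $\gamma\in K^*$. Applying \eqref{reflex} to $N_\Phi(\alpha)=2^{jh/2}\gamma^h$ gives
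$$
\alpha/\bar\alpha=\big(2^jN^*(\gamma)/N_{K/\Q}(\fa)\big)^h,
$$
as required. \hfill$\square$

\medskip
\noindent\textbf{Proof of Theorem \ref{orbit}.} In the first case let $k=K^*\Qab$ and let $I$ be the group of ideals prime to $p\ff$. In the second let $k=K^*(i)$ and let $I$ be the group of ideals prime to $2\ff$. Put $\Lambda=k^\times\lambda(I)$, so that $\Lambda/k^\times$ is finite.

Kneser's theorem \cite{Kn} states that $[k(\Lambda):k]=[\Lambda:k^\times]$ if $i\in k$ and every root of unity of odd prime order in $\Lambda$ belongs to $k$. In the first case this condition is clear. In the second case, let $\zeta$ be such a root of unity, with $\zeta^{-1}\lambda(\fa)\in k$. By Lemma \ref{quartic}, $\fa=u\bar\fa$ with $u\bar u=1$. Since $u^2\equiv u\bar u=1\pmod{\fD}$, we get
$$
\lambda(\fa)^2=\lambda(u\O_K)\,\lambda(\fa\bar\fa)=\pm N_\Phi(u)\,N_{K/\Q}(\fa)\in k.
$$
So $\zeta^2\in k$, and $\zeta\in k$.

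Every $k$-embedding of $k(\Lambda)$ into $\bar\Q$ multiplies the elements of $\Lambda$ by a character of $\Lambda/k^\times$. By the equality of degree and index, every character occurs. By Lemmas \ref{radical} and \ref{quartic}, $\eta$ factors through the surjection $I\to\Lambda/k^\times$ given by $\lambda$. The theorem follows. \hfill$\square$

\begin{coro}\label{key}
Let $K$ and $\lambda$ be as in Theorem \ref{orbit}, and let $\xi$, $\tau$ and $f$ be as in Proposition \ref{criterion}. If $\theta_f(\tau)\neq0$, then $L(1,\lambda)\neq0$.
\end{coro}

\noindent\textbf{Proof.} By Blasius's proof of Deligne's conjecture for Hecke characters of CM fields \cite{Bl}, $L(1,\lambda)=0$ if and only if $L(1,\sigma\circ\lambda)=0$. Now combine Proposition \ref{criterion} and Theorem \ref{orbit}. \hfill$\square$

\section{Special theta values, proofs of the non-vanishing results}

We begin with a theta value which is non-zero for a $2$-adic reason. The fact in characteristic $2$ used in its proof is known (see \cite{LP,FS}), but we include the short argument.

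\begin{prop}\label{ordinary}
Suppose that $A_\tau$ is defined over $\bar\Q$ and has good ordinary reduction at a prime above $2$. If the kernel of reduction on $A_\tau[2]$ is $\frac12\Z^g/\Z^g$, then $\vartheta(\tau)\neq0$.
\end{prop}

\noindent\textbf{Proof.} Let $X\subset A_\tau$ be the divisor of Riemann's theta function. We must show that $0\notin X$. Being symmetric, $X$ is defined over $\bar\Q$, and it specialises to a theta divisor $\tilde X$ on the reduction $\tilde A$.

We claim that some point of $\tilde A[2](\bar{\mathbb F}_2)$ lies outside $\tilde X$. Let $\pi:\tilde A\to B=\tilde A^{(2)}$ be the relative Frobenius and $Y=\tilde X^{(2)}$, so that $\pi^*Y=2\tilde X$. The kernel of $\pi$ is $\mu_2^g$. Hence $\pi_*\O_{\tilde A}$ is the sum of the $2^g$ line bundles on $B$ of order dividing $2$, and
$$
H^0(\tilde A,\O(2\tilde X))=\bigoplus_{y\in B[2](\bar{\mathbb F}_2)}H^0(B,\O(Y+y)).
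$$
So the divisors $\pi^*(Y+y)$ span the linear system $|2\tilde X|$. This system has no base point (see \cite[\S6]{Mu}), so one of them avoids $0$. Since $\pi$ is bijective on points, the claim follows.

By counting, reduction maps $A_\tau[2]$ onto $\tilde A[2](\bar{\mathbb F}_2)$. Thus a whole fibre
$$
\{(\tau a+b)/2:\ b\in\Z^g\},\qquad a\in\Z^g\text{ fixed},
$$
is disjoint from $X$. But $(\tau a+b)/2\in X$ whenever $a\cdot b$ is odd. Therefore $a\equiv0\pmod2$, and this fibre contains $0$. \hfill$\square$

\begin{theorem}\label{main1}
Let $K$ be a CM field satisfying \eqref{P} in which all primes of $F$ above $2$ split. Then every canonical character $\lambda$ of $K$, of any CM type, has $W(\lambda)=1$ and $L(1,\lambda)\neq0$.
\end{theorem}

\noindent\textbf{Proof.} Let $v_0$ be the place of $F$ above $p$ which ramifies in $K$. By the proof of Lemma \ref{local}, any $\xi$ is admissible at almost all places. Multiplying it by an element of $F^\times$, we can make it admissible at every place other than $v_0$, by class field theory.

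Lemma \ref{local} gives a lattice vector $f_v$ at every finite place, including $v_0$. We take $\cL_v$ to be the unit ideal for almost all $v$. The $\cL_v$ then define a fractional ideal $\cL$ of $K$ on which $E$ is unimodular, and $f=\otimes f_v$ satisfies \eqref{char} for the form $Q$ on $\cL/2\cL$ given by $(-1)^Q=\prod_{v\mid2}\varepsilon_v$.

Write $2\O_K=\fq\bar\fq$ with $\fq$ and $\bar\fq$ coprime. The subspaces $\bar\fq\cL/2\cL$ and $\fq\cL/2\cL$ are complementary Lagrangians on which $Q$ vanishes. Choose a symplectic basis of $\cL$ in which they become $\{a=0\}$ and $\{b=0\}$, and let $\tau$ be the CM point. Then $Q(a,b)=a\cdot b$, so $\theta_f=\vartheta$ after scaling $f$. Moreover $\O_K$ acts on $A=A_\tau$, and
$$
A[\fq]=\tfrac12\bar\fq\cL/\cL=\tfrac12\Z^g/\Z^g.
$$

For a prime $\fP$ of $\bar\Q$ above $2$, the set $\{\phi:\phi(\fq)\subset\fP\}$ is a CM type. By Lemma \ref{inertia} we can choose $\fP$ so that it is the type of $A$. Since $A$ has complex multiplication, it is defined over $\bar\Q$ and has good reduction $\tilde A$ at $\fP$.

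Take $x\in\bar\fq$ with $x\equiv1\pmod\fq$. Its eigenvalues on the Lie algebra of $A$ are units at $\fP$, so $x$ is an \'etale endomorphism of the abelian scheme. Hence $A[\bar\fq]$, which has order $2^g$, injects into $\tilde A[2](\bar{\mathbb F}_2)$. So $\tilde A$ is ordinary and $\bar\fq$ kills $\tilde A[2](\bar{\mathbb F}_2)$. It follows that the kernel of reduction on $A[2]$ is $A[\fq]$. Proposition \ref{ordinary} now gives
$$
\Theta(f_\tau\otimes f)=\vartheta(\tau)\neq0.
$$

The element $-1\in T(\Q)$ acts on $f_\tau\otimes f$ by $\nu_{v_0}(-1)$ and preserves $\Theta$. Therefore $\nu_{v_0}(-1)=1$. By Lemma \ref{local}, $\xi$ is admissible at $v_0$ too, and $f$ is fixed by all $T_v^0$. Corollary \ref{key} gives $L(1,\lambda)\neq0$, and hence $W(\lambda)=1$. \hfill$\square$

\begin{theorem}\label{main2}
Let $\lambda$ be a canonical character of a quartic CM field which is not biquadratic. Then $L(1,\lambda)\neq0$ if and only if $W(\lambda)=1$.
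\end{theorem}

\noindent\textbf{Proof.} Suppose that $W(\lambda)=1$, and take $\xi$ admissible at all places. Define $\cL$ and $f=\otimes f_v$ as in the previous proof. By Lemma \ref{local} and Proposition \ref{criterion}, $f$ is even. So, in a suitable symplectic basis of $\cL$, the series $\theta_f$ is a non-zero multiple of $\vartheta$. By Corollary \ref{key} it is enough to show that $\vartheta(\tau)\neq0$ at the CM point.

The surface $A_\tau$ is simple, because $K$ has no imaginary quadratic subfield. It is therefore the Jacobian of a smooth curve of genus $2$, and its symmetric theta divisor $X$ is a copy of that curve. The $2$-torsion points on $X$ are the six fixed points of the hyperelliptic involution. The six odd half-periods lie on $X$, so $0$ does not. \hfill$\square$

\begin{coro}
Let $K$ be a sextic CM field satisfying \eqref{P}. If a canonical character of $K$ has $W(\lambda)=1$ and $L(1,\lambda)=0$, then $\O_K$ is the endomorphism ring of the Jacobian of a hyperelliptic curve of genus $3$.
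\end{coro}

\noindent\textbf{Proof.} The first paragraph of the last proof gives a principally polarised threefold $A_\tau$ with complex multiplication by $\O_K$ and $\vartheta(\tau)=0$. It is simple by Lemma \ref{inertia}. An indecomposable threefold with a vanishing even theta constant is a hyperelliptic Jacobian (see \cite{Ig}). \hfill$\square$

\medskip
In general we use Tsimerman's theorem \cite{Ts}, formerly the Andr\'e--Oort conjecture: a closed subvariety of a congruence quotient of $\mathcal H_g$ contains only finitely many maximal special subvarieties. The argument with roots below is modelled on that of Chai and Oort for Weyl CM points \cite{CO}.

\begin{prop}\label{AO}
Let $f\in\cS(\A_{\mathrm f}^g)$ be even and non-zero. There are only finitely many CM fields $K$ of degree $2g$ satisfying \eqref{P} such that $\theta_f$ vanishes at a point with complex multiplication by $K$.
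\end{prop}

\noindent\textbf{Proof.} The zeros of $\theta_f$ form a closed subvariety $Z$ of a congruence quotient of $\mathcal H_g$. Let $\tau$ be a zero with complex multiplication by such a field $K$. By Lemma \ref{inertia}, $A_\tau$ is simple with endomorphism algebra $K$, so different fields give different points of $Z$. It suffices to show that $\tau$ lies on no special subvariety of positive dimension contained in $Z$.

Suppose that it does. Then $\theta_f$ vanishes on $G(\R)^+\tau$, where $G\subset\mathrm{GSp}(V)$ is a connected reductive $\Q$-group which contains the Mumford--Tate group of $A_\tau$ and is not a torus. The Galois conjugates of the Hodge cocharacter factor through $G$, and by Lemma \ref{inertia} they correspond to all $2^g$ CM types. Their quotients generate the cocharacter group of $T$. Hence $T\subset G$.

The roots of $G$ with respect to $T$ thus form a non-empty, Galois-stable, closed subset $R$ of the root system $\{\pm e_i\pm e_j,\ \pm2e_i\}$ of $\Sp(V)$. The Galois group is transitive on the indices and contains all sign changes. If $R$ contains a short root, it contains $e_i+e_j$ and $e_i-e_j$ for some $i\neq j$, and so also $2e_i$. In all cases $R$ contains every long root. Therefore $G$ contains the group $G_0=\mathrm{Res}_{F/\Q}\,\mathrm{SL}_2$ of $F$-linear symplectic automorphisms of $V$, and $\theta_f$ vanishes on $G_0(\R)\tau$.

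Now change the symplectic basis over $\Q$ so that $V=F\times F$ and $E=\Tr_{F/\Q}(ab'-a'b)$. This replaces $f$ by another even non-zero function $f'$, and it turns the orbit $G_0(\R)\tau$ into $\mathcal H_1^g$. We obtain
$$
\sum_{x\in F}f'(x)\,\underline e\Big(\frac12\sum_{j=1}^g\phi_j(x)^2z_j\Big)=0\qquad\text{for all }z\in\mathcal H_1^g.
$$
The Fourier coefficients of this series are $f'(0)$ and the numbers $2f'(x)$. So $f'=0$, a contradiction. \hfill$\square$

\begin{theorem}\label{main3}
Fix integers $g,n\geq1$. Let $K$ run through the CM fields of degree $2g$ satisfying \eqref{P}, and let $\lambda$ run through the self-dual characters of $K$ with conductor dividing $n\fD$ and $W(\lambda)=1$. Then $L(1,\lambda)\neq0$ for all but finitely many pairs $(K,\lambda)$.
\end{theorem}

\noindent\textbf{Proof.} For each pair take $\xi$ admissible at all places. We show that the basis of $V$ and a non-zero function $f=\otimes_\ell f_\ell$ fixed by all $T_v^0$ can be chosen so that $f$ lies in a finite set depending only on $g$ and $n$.

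If $\ell\nmid2n$, the places above $\ell$ are good. We take the lattice $\cL_\ell=\prod_{v\mid\ell}\cL_v$ and the product $f_\ell$ of the lattice vectors of Lemma \ref{local}. In any symplectic basis of $\cL_\ell$, this is a multiple of the characteristic function of $\Z_\ell^g$.

Let $\ell\mid2n$. There are finitely many possibilities for the algebra with involution $K\otimes\Q_\ell$, for the classes of $\xi$ above $\ell$, and for the restrictions of the $\lambda_v$ to the units. If $v$ splits, this restriction determines the action of $T_v^0$. If not, it leaves at most two possibilities for $\lambda_v$, which is known on $F_v^\times$. So the symplectic space $V\otimes\Q_\ell$, together with the action of $\prod_{v\mid\ell}T_v^0$ on its Heisenberg representation, falls into finitely many isomorphism classes.

For each class we fix a non-zero invariant vector $f_\ell$ and a self-dual $\Z_\ell$-lattice $\cL_\ell$, which need not be an ideal. Written in a symplectic basis of $\cL_\ell$, the line $\CC f_\ell$ is determined up to the action of $\Sp_{2g}(\Z_\ell)$. Its orbit is finite, because the Weil representation is smooth.

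The $\cL_\ell$ define a unimodular lattice in $V$, and a symplectic basis of this lattice has the required property. Each $f$ that occurs is even, by Proposition \ref{criterion}. If $L(1,\lambda)=0$, then $\theta_f$ vanishes at the CM point, by Corollary \ref{key}. Proposition \ref{AO} leaves finitely many fields $K$, and each of them has finitely many characters $\lambda$ of the kind considered. \hfill$\square$

\begin{rk}
Theorem \ref{main1} applies to infinitely many $K$ over every totally real field $F$. For instance, take $K=F(\sqrt{-\varpi})$, where $\varpi\equiv-1\pmod8$ is totally positive and has prime norm $p\nmid6D_F$.

Canonical characters exist whenever \eqref{P} holds and $K/F$ is unramified above $2$. Indeed, $K$ then has no roots of unity other than $\pm1$, and purely imaginary elements have odd valuation at the ramified prime above $p$. So an element of $K$ which generates an ideal coming from $F$ belongs to $F$. The prescribed values on the local units, on the id\`eles of $F$ and at infinity therefore extend to an id\`ele class character.
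\end{rk}

\begin{rk}\label{sharp}
The hypotheses on $K$ in Theorems \ref{main1} and \ref{main2} cannot simply be removed. Let $K=\Q(\sqrt{-7},\sqrt{134})$, and let $\lambda$ be the base change to $K$ of the Hecke character of the curve $X_0(49):y^2=x^3+21x^2+112x$. Then $\lambda$ is canonical, $W(\lambda)=1$, and the prime of $F$ above $2$ splits in $K$. The series $L(s,\lambda)$ is the product of the $L$-series of this curve and of its twist $134y^2=x^3+21x^2+112x$. The twist has the point $(1,1)$ of infinite order, so $L(1,\lambda)=0$ by the theorem of Coates and Wiles \cite{CW}.
\end{rk}

\end{document}
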